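\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{tikz-cd}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[left=3cm,right=3cm,top=2.8cm,bottom=2.8cm]{geometry}

\newcommand{\A}{\mathbf{A}}
\newcommand{\AN}{\mathbf{A}_{\mathbb{N}}}
\newcommand{\G}{\mathbf{G}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bcube}{{\overline{\square}}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\SmlSm}{\mathbf{SmlSm}}
\newcommand{\logH}{\mathbf{log}\mathcal{H}}
\newcommand{\logDA}{\mathbf{log}\mathcal{DA}^{\mathrm{eff}}}
\newcommand{\dNis}{{\mathrm{dNis}}}
\newcommand{\fib}{\operatorname{fib}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\tH}{\widetilde{H}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
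\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{constr}[lemma]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{lemma}

\begin{document}

\title{Morel's structure theorems for logarithmic motivic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the logarithmic versions of Morel's theorems on unstable homotopy sheaves, over any perfect field and without resolution of singularities. An abelian sheaf whose cohomology is $\bcube$-invariant in degrees $0$ and $1$ has $\bcube$-invariant cohomology in all degrees. The fundamental sheaf of a log motivic space is strongly $\bcube$-invariant, and its higher homotopy sheaves are strictly $\bcube$-invariant. We deduce that Postnikov towers exist in the unstable log motivic category, and that the connectivity, Hurewicz and Freudenthal theorems hold there.
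\end{abstract}

\maketitle

\section{Introduction}

Computations in unstable $\A^1$-homotopy theory over a perfect field $k$ rest on two theorems of Morel \cite[Theorems 5.46 and 6.1]{Morel}. The first says that if $H^0$ and $H^1$ of an abelian Nisnevich sheaf are $\A^1$-invariant, then so are all the $H^i$. The second says that the fundamental sheaf of a motivic space has $\A^1$-invariant $H^0$ and $H^1$. Together they show that the Postnikov tower of a connected motivic space consists of motivic spaces, which makes obstruction theory possible.

Binda, Park and {\O}stv{\ae}r \cite{BPO,BPO-SH} built a motivic homotopy theory in which $\A^1$ is replaced by the log scheme $\bcube=(\P^1,\infty)$, so that invariants like Hodge cohomology become representable. Its $\P^1$-stable version is now known to agree with the motivic spectra of Annala--Hoyois--Iwasa \cite{Park}, and it has an unstable version $\logH(k)$. For complexes of abelian sheaves, Binda and Merici \cite{BM} proved connectivity and purity theorems and constructed a homotopy $t$-structure, building on work of Ayoub \cite{Ayoub} on $\P^1$-localization. Saito \cite{Saito} proved that the log sheaves attached to reciprocity sheaves have $\bcube$-invariant cohomology. These results use stability or transfers. To our knowledge, it has remained open whether Morel's two theorems hold in $\logH(k)$.

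The purpose of this note is to prove that they do. A dividing Nisnevich sheaf of groups $G$ is \emph{strongly $\bcube$-invariant} if
\[
H^i_{\dNis}(X,G)\to H^i_{\dNis}(X\times\bcube,G)
\]
is bijective for all $X\in\SmlSm(k)$ and $i=0,1$. An abelian sheaf is \emph{strictly $\bcube$-invariant} if this holds for all $i$. Our results are the following (see Theorems \ref{thm:dividing} and \ref{thm:homotopy-sheaves}).

\begin{thm}\label{thm:intro-A}
Let $k$ be a perfect field. Every strongly $\bcube$-invariant sheaf of abelian groups on $\SmlSm(k)$ is strictly $\bcube$-invariant.
\end{thm}

\begin{thm}\label{thm:intro-B}
Let $k$ be a perfect field and let $\cX\in\logH(k)$ be pointed. Then $\pi_1\cX$ is strongly $\bcube$-invariant, and $\pi_n\cX$ is strictly $\bcube$-invariant for $n\geq2$. If $\cX$ is connected, then $\tau_{\leq n}\cX\in\logH(k)$ for all $n\geq 0$.
\end{thm}

The unstable connectivity, Hurewicz and Freudenthal theorems follow (Corollary \ref{cor:consequences}). We also obtain the analogue of Theorem \ref{thm:intro-A} for $\P^1$-invariant sheaves on smooth schemes (Corollary \ref{cor:P1}).

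Morel's proof of his first theorem (see also \cite{Bachmann}) builds an explicit Rost--Schmid resolution. It identifies local cohomology at a point with a contraction of the sheaf twisted by a line, and it constructs transfers on the contractions. There is no such description in our setting: already for the structure sheaf, local cohomology depends on the whole formal neighborhood. We use neither a resolution nor transfers. The main step is to show that invariance up to degree $n$ forces
\[
H^i(Y-D,F)=0\qquad(1\leq i\leq n)
\]
for a coordinate hyperplane $D$ in a henselian local log scheme $Y$. This computes cohomology with support in $D$ up to degree $n+1$, and the extra degree drives an induction on $n$.

The vanishing comes from Gabber's method of moving supports into a relative projective line \cite{CTHK}. Since $Y$ is henselian, Weierstrass preparation can replace Gabber's presentation lemma, as it does in Quillen's treatment of power series rings \cite[\S7.5]{Quillen}. We choose the projection so that $D$ comes from the base, an idea familiar from the relative Gersten theorem \cite{GL}. Boundary components are removed one at a time by the Zariski square on $\P^1$ that underlies the log Gysin sequence \cite[\S2.4]{BPO-SH}. For Theorem \ref{thm:intro-B} and its corollaries we follow Morel's plan of showing that $\pi_1$ is unramified and lifting torsors in dimension at most two. The additional work concerns the boundary and the dividing covers.

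\subsection*{Notation}
The field $k$ is perfect throughout. Spaces are $\infty$-groupoids, and fibers and fiber products of spaces are homotopy fibers and homotopy fiber products. A sheaf is $n$-connected if its homotopy sheaves are trivial in degrees $\leq n$. Unless we say otherwise, the word \emph{sheaf} and the symbols $H^i$, $K(F,n)$, $BG$ and $\pi_n$ refer from now on to the strict Nisnevich topology. A \emph{dividing sheaf} is a sheaf for the dividing Nisnevich topology.

\section{Recollections on log motivic spaces}

Our references are \cite{BPO} and \cite{BPO-SH}. An object $X$ of $\SmlSm(k)$ is a smooth separated $k$-scheme of finite type together with a strict normal crossing divisor $\partial X$, its \emph{boundary}. A morphism $f\colon X\to Y$ is a map of schemes with $f^{-1}(\partial Y)\subseteq\partial X$. An \'etale map is \emph{strict} if equality holds. We use the objects
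\[
\bcube=(\P^1,\infty),\qquad \AN=(\A^1,0),\qquad \G=(\P^1,0+\infty),
\]
as well as $\A^1$ and $\G_m$ with empty boundary. All of them are pointed at $1$.

A noetherian log scheme is \emph{essentially smooth} if it is a cofiltered limit of objects of $\SmlSm(k)$ along strict affine \'etale maps. We extend presheaves to such limits by taking colimits. A sheaf then restricts to a sheaf on the small Nisnevich site of any essentially smooth $W$. This site has homotopy dimension at most $d=\dim W$ \cite[\S3]{CM}. In particular:
\begin{itemize}
\item a sheaf on $W$ with contractible stalks is contractible;
\item a $(d-1)$-connected sheaf on $W$ has a global section;
\item $H^i(W,F)=0$ for $i>d$.
\end{itemize}
For a pointed sheaf $\cX$ and a closed subset $Z\subseteq W$ we put $\cX_Z(W)=\fib(\cX(W)\to\cX(W-Z))$. By Nisnevich excision, this space does not change if $W$ is replaced by a strict pro-\'etale neighborhood of $Z$.

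By a \emph{point} we mean the henselization $W^h_w$ of an essentially smooth $W$ at some $w\in W$, with the induced boundary. A point of dimension $0$ is called a \emph{field}. Since $k$ is perfect, the residue field $\kappa$ of a point $Y$ has a separating transcendence basis, so it lifts to a subfield of $\mathcal{O}(Y)$ containing $k$. Fix such a lift. A regular system of parameters $x_1,\dots,x_d$ then identifies the scheme underlying $Y$ with the henselization of $\A^d_\kappa$ at the origin. We call it a \emph{coordinate system} if every component of $\partial Y$ is one of the $V(x_i)$, and we then call the $V(x_i)$ \emph{coordinate hyperplanes}. For every coordinate hyperplane $D$ we can therefore write
\[
Y=(X\times S)^h,\qquad D=X\times\{0\}.
\]
Here $X$ is a point, $S=\AN$ if $D\subseteq\partial Y$ and $S=\A^1$ otherwise, and the henselization is taken at the closed point of $X\times\{0\}$.

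A \emph{dividing cover} $Y\to X$ in $\SmlSm(k)$ is, Zariski locally on $X$, the pullback along a chart $X\to\AN^r$ of the toric map given by a smooth subdivision of the positive orthant. It is proper and birational, and it is an isomorphism away from the pairwise intersections of the components of $\partial X$. The basic example is a \emph{corner blow-up}: the blow-up of the intersection of two components of $\partial X$, with the preimage of $\partial X$ as boundary. We need the following facts.
\begin{enumerate}
\item[(D1)] A sheaf is a dividing sheaf if and only if it sends dividing covers to equivalences. Every dividing Nisnevich cover of $X$ is refined by a strict Nisnevich cover of a dividing cover of $X$. See \cite[\S3]{BPO} and \cite[\S2]{BPO-SH}.
\item[(D2)] For an abelian dividing sheaf $F$ we have $H^i_{\dNis}(X,F)=\varinjlim_Y H^i(Y,F)$, where $Y$ runs over the dividing covers of $X$ in $\SmlSm(k)$ \cite[Theorem 5.1.8]{BPO}.
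\item[(D3)] Zariski locally on $X$, every dividing cover is dominated by a finite composite of corner blow-ups. This is the theorem of De Concini and Procesi \cite{DCP} that any subdivision of a smooth fan is refined by a sequence of star subdivisions along two-dimensional cones.
\end{enumerate}

A \emph{log motivic space} is a dividing sheaf of spaces $\cX$ such that $\cX(X)\to\cX(X\times\bcube)$ is an equivalence for all $X$. These form the $\infty$-category $\logH(k)$. We write $L$ for the localization functor from dividing sheaves to $\logH(k)$. It preserves finite products, since $\cX(X\times-)$ is a log motivic space whenever $\cX$ is.

For a pointed sheaf $\cX$ and a pointed object $C$ of $\SmlSm(k)$, let $\cX^C$ be the sheaf
\[
X\mapsto\fib\bigl(\cX(X\times C)\to\cX(X)\bigr),
\]
where the map is restriction to the base point. We say that $\cX$ is \emph{$C$-null} if $\cX^C$ is contractible, and we abbreviate $\bcube$-null to \emph{null}. For an abelian sheaf $F$, the base point gives a splitting $H^i(X\times C,F)=H^i(X,F)\oplus\tH^i(X\times C,F)$. Thus $K(F,n)$ is $C$-null if and only if $\tH^i(X\times C,F)=0$ for all $X$ and all $i\leq n$.

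\begin{lemma}\label{lem:null}
Let $C$ and $C'$ be pointed objects of $\SmlSm(k)$.
\begin{enumerate}
\item If $\cX$ is $C$-null, then so are $\Omega\cX$, $\cX^{C'}$ and every pointed subsheaf of $\cX$.
\item If $K(F,1)$ is $C$-null, then so is $K(F^{C'},1)$.
\item A null dividing sheaf that is connected for the dividing topology is a log motivic space.
\end{enumerate}
\end{lemma}

\begin{proof}
The functor $(-)^C$ preserves limits, hence monomorphisms, and it commutes with $(-)^{C'}$. This gives (1). For (2), note that $K(F^{C'},1)$ is the component of the base point in $K(F,1)^{C'}$. In (3), the map of dividing sheaves $\cX(-\times\bcube)\to\cX$ becomes an equivalence after pullback along the effective epimorphism $*\to\cX$. It is therefore an equivalence.
\end{proof}

In particular, a dividing sheaf of groups $G$ is strongly $\bcube$-invariant if and only if its dividing classifying space $B_{\dNis}G$ is null.

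\section{Extending sections of null sheaves}

In this section $\cX$ is a null sheaf. We show that a generic section of $\pi_1\cX$ has at most one extension, and that it extends as soon as it does so in codimension one.

\begin{constr}\label{constr}
Let $S\in\{\A^1,\AN\}$. Put $\overline S=(\P^1,\infty)$ if $S=\A^1$ and $\overline S=(\P^1,0)$ if $S=\AN$, and let $S'=\overline S-\{0\}$. Then $S$ is open in $\overline S$, and $\overline S\cong\bcube$ as pointed objects.

Let $X$ be a point, $Y=(X\times S)^h$ and $D=X\times\{0\}$. When $S=\AN$, we also put $Y_0=(X\times\A^1)^h$. This is $Y$ with $D$ deleted from the boundary. We have cartesian squares
\[
\begin{tikzcd}
\cX^{\overline S}(X)\ar[r]\ar[d]&\cX^{S'}(X)\ar[d]\\
\cX(Y)\ar[r]&\cX(Y-D)
\end{tikzcd}
\qquad\text{and, if $S=\AN$,}\qquad
\begin{tikzcd}
\cX^{\bcube}(X)\ar[r]\ar[d]&\cX^{\G}(X)\ar[d]\\
\cX(Y_0)\ar[r]&\cX(Y).
\end{tikzcd}
\]
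The first is excision along $X\times\{0\}$ in $X\times\overline S$. The second follows by comparing the same excision squares for $\bcube$ and for $\G$, which agree away from $0$.

The upper left corners are contractible. By the Mayer--Vietoris sequences, multiplication of loops therefore gives bijections of sets
\begin{align}
\pi_1\cX(Y)\times\pi_1\cX^{S'}(X)&\xrightarrow{\ \sim\ }\pi_1\bigl(\cX(Y-D)\bigr),\label{eq:polar}\\
\pi_1\cX(Y_0)\times\pi_1\cX^{\G}(X)&\xrightarrow{\ \sim\ }\pi_1\cX(Y)\qquad(S=\AN).\label{eq:residue}
\end{align}
They are compatible with replacing $X$ by its henselization at any $x\in X$. This replaces $Y$ by its henselization at $(x,0)$, which we denote by $Y_x$.
\end{constr}

We call a closed subset $Z$ of $Y=(X\times S)^h$ \emph{horizontal} if it does not contain the closed fiber of $Y\to X$.

\begin{lemma}\label{lem:weierstrass}
\leavevmode
\begin{enumerate}
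\item A horizontal $Z$ is finite over $X$. It maps isomorphically onto a closed subset of $X\times\overline S$ disjoint from $X\times\{1\}$, of which $Y$ is a strict pro-\'etale neighborhood.
\item Let $Y$ be a point of dimension $d\geq1$ with empty boundary, and let $Z\subsetneq Y$ be closed. There is a presentation $Y=(X\times\A^1)^h$ for which $Z$ is horizontal. If $d\geq2$ and $D$ is a coordinate hyperplane not contained in $Z$, we can also arrange that $D$ is the preimage of a closed subset of $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $t$ be the coordinate on $S$ and $\kappa$ the residue field. We may enlarge $Z$ to $V(h)$, where $h$ is a non-unit that is nonzero on the closed fiber. The function $h$ is defined on an \'etale neighborhood of the origin in $X\times\A^1$, and its zero scheme is quasi-finite over $X$ at the origin. Since $X$ is henselian, the local ring of this zero scheme at the origin is finite over $\mathcal{O}(X)$. It is then henselian, so it equals $\mathcal{O}(Y)/(h)$.

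Modulo the maximal ideal of $\mathcal{O}(X)$ this ring is $\kappa[t]/(t^m)$ for some $m$, so it is generated by $t$ over $\mathcal{O}(X)$. Hence $Z$ is closed in $X\times\A^1$, and it is closed in $X\times\P^1$ because it is finite over $X$. It is local with closed point the origin, so it misses $X\times\{1\}$. Its preimage in $Y$ is its henselization, which is $Z$ itself.

(2) Choose $h\neq0$ vanishing on $Z$ and coordinates $x_1,\dots,x_{d-1},t$, and view $h$ as a power series over $\kappa$. As in the usual proof of Weierstrass preparation, there are $e_i\geq1$ with $h(t^{e_1},\dots,t^{e_{d-1}},t)\neq0$. Take the $x_i-t^{e_i}$ as coordinates on $X$.

For the last assertion let $D=V(x_1)$ and choose $h$ not divisible by $x_1$. Apply the same substitution to $h(0,x_2,\dots,x_{d-1},t)$, leaving $x_1$ unchanged.
\end{proof}

\begin{lemma}\label{lem:efface}
Let $Z\subseteq Y=(X\times S)^h$ be horizontal.
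\begin{enumerate}
\item If $U\subseteq Y$ is the preimage of an open subset $X'\subseteq X$, then $\cX_{Z\cap U}(U)\to\cX(U)$ is nullhomotopic.
\item Let $T\subseteq X$ be the image of $Z$ and let $Z'\subseteq Y$ be the preimage of $T$. Then $\cX_Z(Y)\to\cX_{Z'}(Y)$ is nullhomotopic.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Lemma \ref{lem:weierstrass} and excision, the source is $\cX_{Z\cap U}(X'\times\overline S)$, and the map factors through $\cX(X'\times\overline S)$. Since $Z$ misses the section $1$, it factors through $\cX^{\overline S}(X')\simeq*$.

(2) In the same way, the map factors through the fiber of the restriction to the section $1$, namely $\cX_{T\times\overline S}(X\times\overline S)\to\cX_T(X)$. This fiber is $(\cX^{\overline S})_T(X)\simeq*$.
\end{proof}

\begin{cor}\label{cor:pi0}
Let $Y$ be a point with generic point $\eta$. The map $\pi_0(\cX(U))\to\pi_0(\cX(\eta))$ has trivial kernel in each of the following cases:
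\begin{enumerate}
\item $\partial Y=\emptyset$ and $U=Y$;
\item $\partial Y=\emptyset$ and $U=Y-D$ for a coordinate hyperplane $D$;
\item $\dim Y\leq2$ and $U=Y$.
\end{enumerate}
\end{cor}

\begin{proof}
We may assume $U\neq\eta$. An element $a$ of the kernel lifts to $\cX_{Z\cap U}(U)$, where $Z$ is the closure in $Y$ of a proper closed subset of $U$. In case (2) we have $D\not\subseteq Z$ and $\dim Y\geq2$. So (1) and (2) follow from Lemma \ref{lem:weierstrass}(2) and Lemma \ref{lem:efface}(1).

In case (3), if $\dim Y=1$ then $Z$ is horizontal. Suppose $\dim Y=2$, with coordinates $x,t$, and let $D=V(x)$. Then $D$ is the closed fiber of the projection to the $x$-axis. The closure of any proper closed subset of $Y-D$ is horizontal for this projection, so $a$ is trivial on $Y-D$ by Lemma \ref{lem:efface}(1). Hence $a$ lifts to $\cX_D(Y)$. As $D$ is horizontal for the projection to the $t$-axis, the same lemma shows that $a$ is trivial.
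\end{proof}

Let $W$ be integral and essentially smooth, with generic point $\eta$, and let $P$ be a sheaf of sets over $W$. We say that $s\in P(\eta)$ is \emph{regular at $w\in W$} if its pullback to the generic point of $W^h_w$ comes from $P(W^h_w)$.

\begin{lemma}\label{lem:lift}
Let $g\in\pi_1\cX(\eta)$ be regular at all points of codimension one of $W$. Then $g$ lifts to $\pi_1(\cX(W-T))$ for some closed $T\subseteq W$ of codimension at least two.
\end{lemma}

\begin{proof}
Lift $g$ to $\pi_1(\cX(W-Z))$ for a proper closed subset $Z$, and consider its boundary in $\pi_0(\cX_Z(W))$. By excision,
\[
\varinjlim_T\cX_{Z-T}(W-T)\simeq\prod_z\cX_z(W^h_z).
\]
Here $T$ runs over the closed subsets of $Z$ of codimension at least two in $W$, and $z$ runs over the points of $Z$ of codimension one in $W$. By regularity, the boundary of $g$ is trivial in each factor. So it is trivial over some $W-T$.
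\end{proof}

\begin{prop}\label{prop:hartogs}
Let $G=\pi_1\cX$, and let $W$ be integral and essentially smooth with generic point $\eta$. Then $G(W)\to G(\eta)$ is injective, and its image consists of the elements that are regular at all points of codimension one. The same holds for every strict Nisnevich $G$-torsor on $W$.
\end{prop}

\begin{proof}
It suffices to treat $G$ itself on a point $Y$. Indeed, injectivity on points implies injectivity in general. Local extensions of a generic section are then unique, so they glue. We argue by induction on the number of components of $\partial Y$, for all null sheaves at once.

\emph{Injectivity.} If $\partial Y=\emptyset$, apply Corollary \ref{cor:pi0}(1) to $\Omega\cX$. Otherwise write $Y=(X\times\AN)^h$, let $\xi$ be the generic point of $X$, and put $G'=\pi_1\cX^{\G}$. Let $g\in G(Y)$ be generically trivial. By \eqref{eq:residue} we have $g=ab$ with $a\in G(Y_0)$ and $b\in G'(X)$.

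By \eqref{eq:polar} over $\xi$, the group $G(Y_\xi)$ injects into the value of $G$ at the generic point of $Y_\xi$. So $g$ is trivial on $Y_\xi$, and \eqref{eq:residue} over $\xi$ gives $b|_\xi=1$. Both $X$ and $Y_0$ have fewer boundary components than $Y$. By induction we get first $b=1$ and then $a=1$.

\emph{Extension.} Let $g\in G(\eta)$ be regular in codimension one. We may assume $\dim Y\geq2$.

Suppose first that $\partial Y=\emptyset$. By Lemma \ref{lem:lift}, $g$ lifts to $\pi_1(\cX(Y-Z))$ with $Z$ of codimension at least two. Choose a presentation $Y=(X\times\A^1)^h$ for which $Z$ is horizontal. Since $\dim Z<\dim X$, the subset $Z'$ of Lemma \ref{lem:efface}(2) is not all of $Y$. The boundary of $g$ becomes trivial in $\pi_0(\cX_{Z'}(Y))$. Hence $g|_{Y-Z'}$ comes from $G(Y)$.

Now let $Y=(X\times\AN)^h$, and suppose that $\dim Y=2$. Then $Y-D$ has dimension one, so $g$ lifts to $\pi_1(\cX(Y-D))$ by Lemma \ref{lem:lift}. By \eqref{eq:polar}, the lift is $ac$ with $a\in G(Y)$ and $c\in\pi_1\cX^{S'}(X)$. Since $g$ is regular at the generic point of $D$, the bijection \eqref{eq:polar} over $\xi$ gives $c|_\xi=1$. Injectivity for $\cX^{S'}$ gives $c=1$, so $g\in G(Y)$.

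Finally, let $Y=(X\times\AN)^h$ have any dimension. We have $g\in G(Y_\xi)$. Let $b\in G'(\xi)$ be its second component under \eqref{eq:residue}. If $x\in X$ has codimension one, then $g\in G(Y_x)$ by the two-dimensional case, so $b$ is regular at $x$. By induction $b\in G'(X)$. The element $gb^{-1}$ is regular on $Y_0$ at the generic point of $D$, by the choice of $b$. It is regular at the other points of codimension one, since $Y$ and $Y_0$ agree away from $D$. By induction $gb^{-1}\in G(Y_0)$, and so $g\in G(Y)$.
\end{proof}

\section{Proof of Theorem \ref{thm:intro-A}}

We first work in the strict Nisnevich topology and then compare it with the dividing topology. For a pointed sheaf $\cN$ and $S\in\{\A^1,\AN\}$, let $\Gamma_S\cN$ be the sheaf
\[
X\mapsto\cN_{X\times\{0\}}(X\times S).
\]
The functor $\Gamma_S$ commutes with $\Omega$ and with $(-)^C$. If $\cN$ is null, then excision gives
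\[
\Gamma_S\cN\simeq\fib(\cN^{\overline S}\to\cN^{S'})\simeq\Omega\cN^{S'}.
\]

\begin{lemma}\label{lem:detect}
Let $\cN$ be a pointed sheaf. Suppose that $\cN(K)$ is contractible for all fields $K$, and that $\Gamma_S\cN$ is contractible for $S=\A^1$ and $S=\AN$. Then $\cN$ is contractible.
\end{lemma}

\begin{proof}
We show that $\cN(Y)\simeq*$ for every point $Y$, by induction on its dimension. If $\dim Y>0$, write $Y=(X\times S)^h$. There is a fiber sequence
\[
\Gamma_S\cN(X)\to\cN(Y)\to\cN(Y-D).
\]
All henselizations of $Y-D$ have smaller dimension than $Y$, so the base is contractible. The fiber is contractible by assumption.
\end{proof}

Let $\mathcal{C}$ be the class of abelian sheaves $F$ such that $K(F,1)$ is null. By Lemma \ref{lem:null}(2), it is stable under $F\mapsto F^C$. We write $F_W$ for the restriction of $F$ to the small Nisnevich site of $W$.

\begin{lemma}\label{lem:gysin}
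Let $F\in\mathcal{C}$, let $X$ be essentially smooth and let $i\colon X\to X\times\A^1$ be the zero section. There is an exact sequence
\[
0\to F_{X\times\A^1}\to F_{X\times\AN}\to i_*(F^{\G})_X\to0.
\]
\end{lemma}

\begin{proof}
The cone of $F_{X\times\A^1}\to F_{X\times\AN}$ is $i_*Q$ for a complex $Q$ in degrees $-1$ and $0$. The cone of $F_{X\times\bcube}\to F_{X\times\G}$ is the same complex, placed on the zero section. So for $V$ \'etale over $X$, the complex $R\Gamma(V,Q)$ is the cone of
\[
\widetilde{R\Gamma}(V\times\bcube,F)\to\widetilde{R\Gamma}(V\times\G,F).
\]
The source has no cohomology in degrees $\leq1$. Hence $H^{-1}(V,Q)=0$ and $H^0(V,Q)=F^{\G}(V)$.
\end{proof}

For $n\geq1$ consider the following condition, which holds for $n=1$ by definition:
\begin{equation}\label{star}
\tag{$\star_n$} K(F,n)\text{ is null for every }F\in\mathcal{C}.
\end{equation}

\begin{prop}\label{prop:vanishing}
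Assume \eqref{star} and let $F\in\mathcal{C}$.
\begin{enumerate}
\item If $Y$ is a point and $D$ is a coordinate hyperplane, then $H^j(Y-D,F)=0$ for $1\leq j\leq n$.
\item For $S\in\{\A^1,\AN\}$ we have $\Gamma_SK(F,n+1)\simeq K(F^{S'},n)$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) We argue by induction on the number of components of $\partial Y$ other than $D$, for all $F\in\mathcal{C}$ at once. Suppose there are none. Then $Y-D$ does not change if we delete the boundary of $Y$. The sheaf $K(F,j)$ is null, and $H^j(\eta,F)=0$ for the generic point $\eta$. So the claim follows from Corollary \ref{cor:pi0}(2).

Otherwise, use such a component to write $Y=(X\times\AN)^h$, in such a way that $D$ is the preimage of a coordinate hyperplane $D_X$ of $X$. Let $Y_0=(X\times\A^1)^h$. Restricting Lemma \ref{lem:gysin} to the complement of $D$ gives an exact sequence
\[
H^j(Y_0-D,F)\to H^j(Y-D,F)\to H^j(X-D_X,F^{\G}).
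\]
The outer terms vanish by induction.

(2) Let $X$ be a point, $Y=(X\times S)^h$ and $D=X\times\{0\}$. The stalk of $\Gamma_SK(F,n+1)$ at $X$ has homotopy groups $\pi_i=H^{n+1-i}_D(Y,F)$. For $0\leq i<n$ this group is $H^{n-i}(Y-D,F)$, which vanishes by (1). Moreover
\[
\Omega^n\Gamma_SK(F,n+1)\simeq\Gamma_SK(F,1)\simeq\Omega K(F,1)^{S'}\simeq F^{S'},
\]
compatibly with the group structures. So the only nontrivial homotopy sheaf is $F^{S'}$, in degree $n$.
\end{proof}

\begin{thm}\label{thm:strict}
Let $F$ be an abelian strict Nisnevich sheaf on $\SmlSm(k)$. If $H^0(-,F)$ and $H^1(-,F)$ are $\bcube$-invariant, then so is $H^i(-,F)$ for every $i$.
\end{thm}

\begin{proof}
We show that \eqref{star} implies $(\star_{n+1})$. Let $F\in\mathcal{C}$ and $\cN=K(F,n+1)^{\bcube}$. For a field $K$, the homotopy groups of $\cN(K)$ are the groups $\tH^j(K\times\bcube,F)$ with $j\leq n+1$. They vanish for $j\leq1$ because $F\in\mathcal{C}$, and for $j\geq2$ because $K\times\bcube$ has dimension one. By Proposition \ref{prop:vanishing}(2),
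\[
\Gamma_S\cN\simeq K(F^{S'},n)^{\bcube}.
\]
This is contractible by \eqref{star}, since $F^{S'}\in\mathcal{C}$. Lemma \ref{lem:detect} shows that $\cN$ is contractible.
\end{proof}

In particular, Proposition \ref{prop:vanishing} holds for every $n$.

\begin{cor}\label{cor:P1}
Let $F$ be an abelian Nisnevich sheaf on smooth $k$-schemes. If $H^i(X,F)\to H^i(X\times\P^1,F)$ is bijective for all $X$ and $i=0,1$, then it is bijective for all $X$ and all $i$.
\end{cor}

\begin{proof}
Extend $F$ to $\SmlSm(k)$ by ignoring the boundary, and apply Theorem \ref{thm:strict}.
\end{proof}

\begin{remark}
Morel's theorem for an abelian sheaf $F$ with $\A^1$-invariant $H^0$ and $H^1$ is also a special case. The sheaf $F'(X)=F(X-\partial X)$ lies in $\mathcal{C}$, because $H^1(X,F')$ injects into $H^1(X-\partial X,F)$. By Proposition \ref{prop:vanishing}(1), the higher direct images of $F$ along $X\times\A^1\to X\times\P^1$ vanish for $X$ smooth. Hence $H^i(X\times\A^1,F)=H^i(X\times\bcube,F')=H^i(X,F)$.
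\end{remark}

We turn to dividing covers. Let $B\to\bcube^2$ be the corner blow-up at $(\infty,\infty)$, pointed at $(1,1)$. Let $F\in\mathcal{C}$, let $X$ be a point, and let $f\colon X\times B\to X\times\bcube^2$ be the induced map. The cone of
\[
F_{X\times\bcube^2}\to Rf_*F_{X\times B}
\]
is supported on $X\times\{(\infty,\infty)\}$, which is henselian local. Its stalk at the closed point is therefore its complex of global sections. By Theorem \ref{thm:strict}, this stalk is $\widetilde{R\Gamma}(X\times B,F)$.

\begin{lemma}\label{lem:H2}
For $F\in\mathcal{C}$ and every field $K$ we have $H^2(K\times B,F)=0$.
\end{lemma}

\begin{proof}
Let $W$ be the henselization of $K\times\bcube^2$ at the corner, and let $V\to W$ be its corner blow-up, with exceptional curve $E$. By the preceding discussion, the group in question is $H^2(V,F)$. Since $\dim V=2$, it is generated by the images of the groups $H^2_y(V,F)$, where $y$ has codimension two. These $y$ are the closed points of $E$.

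Fix such a $y$. Choose coordinates $e,u\in\mathcal{O}_{V,y}$ with $e$ an equation of $E$. If $y$ lies on a second boundary component, then $u$ is an equation of it. Let $Z$ be the closure in $V$ of $\Spec\mathcal{O}_{V,y}/(u)$. It is an integral curve different from $E$, so it is proper and quasi-finite over $W$. Being integral and finite over a henselian local scheme, $Z$ is henselian local, with closed point $y$. Thus $V^h_y$ is a pro-\'etale neighborhood of $Z$, in which $Z$ is a coordinate hyperplane. The map $H^2_y(V,F)\to H^2(V,F)$ factors through
\[
H^2_Z(V,F)=H^2_Z(V^h_y,F)=H^1(V^h_y-Z,F).
\]
This group vanishes by Proposition \ref{prop:vanishing}(1).
\end{proof}

\begin{thm}\label{thm:dividing}
Let $F$ be a strongly $\bcube$-invariant dividing sheaf of abelian groups. Then $H^i(X,F)=H^i_{\dNis}(X,F)$ for all $X\in\SmlSm(k)$ and all $i$, and $F$ is strictly $\bcube$-invariant.
\end{thm}

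\begin{proof}
Let $\mathcal{C}'\subseteq\mathcal{C}$ consist of the sheaves $M$ for which $K(M,1)$ is also $B$-null. It is stable under $M\mapsto M^C$ by Lemma \ref{lem:null}(2). The log motivic space $B_{\dNis}F$ is null and $B$-null, and $K(F,1)$ is a pointed subsheaf of it. So $F\in\mathcal{C}'$.

We claim that $K(M,n)$ is $B$-null for all $M\in\mathcal{C}'$ and all $n\geq1$. Suppose this holds for $n$, and put $\cN=K(M,n+1)^B$. For a field $K$, the group $\tH^j(K\times B,M)$ vanishes for $j\leq1$ by assumption, for $j=2$ by Lemma \ref{lem:H2}, and for $j\geq3$ by dimension. Moreover $\Gamma_S\cN\simeq K(M^{S'},n)^B\simeq*$. Lemma \ref{lem:detect} proves the claim for $n+1$.

Let $f\colon Y\to X$ be any corner blow-up. The henselization of $X$ at a point of the center is isomorphic to the henselization of $X_0\times\bcube^2$ at the corner, for some point $X_0$. So the corresponding stalk of the cone of $F_X\to Rf_*F_Y$ is $\widetilde{R\Gamma}(X_0\times B,F)$, which is zero by the claim. Thus $H^i(X,F)=H^i(Y,F)$.

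By (D2) and (D3), the map $R\Gamma(-,F)\to R\Gamma_{\dNis}(-,F)$ is now an equivalence on Zariski stalks. Hence it is an equivalence, and Theorem \ref{thm:strict} shows that $F$ is strictly $\bcube$-invariant.
\end{proof}

\begin{remark}
Invariance of $H^0$ alone is not enough. Let $F(X)=\Gamma(X,\operatorname{Sym}^2\Omega^1_{X/k}(\log\partial X))$. Since $\Omega^1_{\P^1}(\log\infty)=\mathcal{O}(-1)$, we have $F(X\times\bcube)=F(X)$. But $H^1(\bcube,F)=H^1(\P^1,\mathcal{O}(-2))\neq0$.
\end{remark}

\section{Proof of Theorem \ref{thm:intro-B}}

Let $\cX$ be a pointed log motivic space and let $G=\pi_1\cX$. A dividing cover is birational and is an isomorphism outside a subset of codimension two of its target. By Proposition \ref{prop:hartogs}, $G$ sends dividing covers to isomorphisms. So $G$ is a dividing sheaf, and it is also the fundamental sheaf of $\cX$ for the dividing topology. The same applies to $\pi_n\cX=\pi_1\Omega^{n-1}\cX$.

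We call a torsor for the dividing Nisnevich topology a \emph{dividing torsor}. By (D1), it becomes a strict Nisnevich torsor on some dividing cover.

\begin{lemma}\label{lem:G-invariant}
For $X$ essentially smooth, the map $G(X)\to G(X\times\bcube)$ is bijective.
\end{lemma}

\begin{proof}
We must show that restriction to $X\times\{1\}$ is injective. By Proposition \ref{prop:hartogs} we may assume that $X$ is a field $K$. Then $K\times\bcube$ has dimension one. By Lemma \ref{lem:lift} and Proposition \ref{prop:hartogs}, the map $G(K)=\pi_1(\cX(K\times\bcube))\to G(K\times\bcube)$ is surjective.
\end{proof}

\begin{lemma}\label{lem:small-torsors}
Let $P$ be a dividing $G$-torsor on $W\in\SmlSm(k)$, and let $W'\to W$ be strict and pro-\'etale. Suppose that either $W'=Y$ for a point $Y$ of dimension at most two, or $W'=Y\times\bcube$ for a point $Y$ of dimension at most one. Then $P(W')\neq\emptyset$.
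\end{lemma}

\begin{proof}
Choose a dividing cover of $W$ on which $P$ is a strict Nisnevich torsor, and let $V\to W'$ be its base change. Let $\cX_0\subseteq\cX$ be the component of the base point for the strict Nisnevich topology. The fibers of $\cX_0\to BG$ are $1$-connected and $\dim V\leq2$. Hence $P|_V$ lifts to some $a\in\cX_0(V)$.

Since $\cX$ is a log motivic space, $\cX(Y)\simeq\cX(W')\simeq\cX(V)$. So $a$ comes from some $a'\in\cX(Y)$. The generic point $\eta$ of $Y$ lifts to $V$; in the second case, use the section $1$. As $\cX_0(\eta)$ is connected, $a'$ is generically trivial. By Corollary \ref{cor:pi0}(3) it is trivial. So $a$ is trivial in $\cX(V)$, and hence in $\cX_0(V)$. This gives $P(W')=P(V)\neq\emptyset$.
\end{proof}

\begin{lemma}\label{lem:dividing-hartogs}
Let $W\in\SmlSm(k)$ be integral with generic point $\eta$, and let $P$ be a dividing $G$-torsor on $W$. Every $s\in P(\eta)$ that is regular at the points of codimension one of $W$ extends uniquely to $W$.
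\end{lemma}

\begin{proof}
Uniqueness follows from Proposition \ref{prop:hartogs}, so the question is Zariski local on $W$. By (D1) and (D3) we may assume that there are corner blow-ups $W_m\to\dots\to W_0=W$ such that $P$ is a strict Nisnevich torsor on $W_m$.

We show by induction on $i$ that $s$ is regular in codimension one on $W_i$. The only new points of codimension one on $W_{i+1}$ lie over generic points $w$ of the center in $W_i$. The point $(W_i)^h_w$ has dimension two, so $P$ is trivial on it by Lemma \ref{lem:small-torsors}. By Proposition \ref{prop:hartogs}, $s$ is regular at $w$. It is therefore regular at every point over $w$.

Proposition \ref{prop:hartogs} on $W_m$ now gives $s\in P(W_m)=P(W)$.
\end{proof}

From here on, connectivity, homotopy sheaves, truncations and colimits are taken in dividing sheaves.

\begin{thm}\label{thm:homotopy-sheaves}
Let $\cX$ be a pointed log motivic space. Then $\pi_1\cX$ is strongly $\bcube$-invariant, and $\pi_n\cX$ is strictly $\bcube$-invariant for $n\geq2$. If $\cX$ is connected, then $\tau_{\leq n}\cX$ is a log motivic space for all $n\geq0$.
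\end{thm}

\begin{proof}
We show that $B_{\dNis}G$ is null. Let $X\in\SmlSm(k)$ be integral with generic point $\xi$. Let $P$ be a dividing $G$-torsor on $X\times\bcube$, with a section $s_1$ over $X\times\{1\}$. We must show that $s_1$ extends uniquely to $X\times\bcube$. Uniqueness is Lemma \ref{lem:G-invariant}.

By Lemmas \ref{lem:small-torsors} and \ref{lem:G-invariant}, $s_1$ extends uniquely to a section $s$ over $\xi\times\bcube$. In the same way it extends over $X^h_x\times\bcube$ for every $x\in X$ of codimension one. By uniqueness, this extension agrees with $s$ over the generic point of $X^h_x$. So $s$ is regular at all points of codimension one of $X\times\bcube$, and it extends by Lemma \ref{lem:dividing-hartogs}. The extension restricts to $s_1$ at $\xi$, and hence on $X$. Thus $G$ is strongly $\bcube$-invariant.

Applying this to $\Omega^{n-1}\cX$ and using Theorem \ref{thm:dividing} gives the assertion on $\pi_n\cX$.

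Finally, let $\cX$ be connected. Then $\tau_{\leq1}\cX=B_{\dNis}G$ is null. For $n\geq2$, the fiber of $\tau_{\leq n}\cX\to\tau_{\leq n-1}\cX$ is the $n$-th dividing Eilenberg--Mac Lane sheaf of $\pi_n\cX$, which is null. By induction every $\tau_{\leq n}\cX$ is null, and Lemma \ref{lem:null}(3) applies.
\end{proof}

For a pointed dividing sheaf $\cY$, let $\widetilde h_i(\cY)$ be the $i$-th homology sheaf of the $\bcube$-localization of the reduced chain complex $\widetilde\Z[\cY]$. This localization is the reduced motive of $\cY$ in $\logDA(k,\Z)$. We can now draw the same consequences as in \cite[Chapter 6]{Morel}.

\begin{cor}\label{cor:consequences}
Let $\cY$ be a pointed dividing sheaf of spaces.
\begin{enumerate}
\item \emph{(Connectivity)} If $\cY$ is $n$-connected for some $n\geq0$, then so is $L\cY$.
\item \emph{(Loops)} If $\cY$ is $1$-connected, then $L\Omega\cY\to\Omega L\cY$ is an isomorphism on all homotopy sheaves.
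\item \emph{(Hurewicz)} If $L\cY$ is $(n-1)$-connected with $n\geq2$, then $\widetilde h_i(\cY)=0$ for $i<n$ and $\pi_nL\cY\cong\widetilde h_n(\cY)$.
\item \emph{(Freudenthal)} If $L\cY$ is $(n-1)$-connected with $n\geq2$, then $\pi_iL\cY\to\pi_{i+1}L\Sigma\cY$ is an isomorphism for $i\leq2n-2$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) The component of the base point in $L\cY$ is a log motivic space by Lemma \ref{lem:null}, and $\cY\to L\cY$ factors through it. So its inclusion has a section, and $L\cY$ is connected. By Theorem \ref{thm:homotopy-sheaves}, $\tau_{\leq n}L\cY$ is a log motivic space. The map $\cY\to\tau_{\leq n}L\cY$ is nullhomotopic, hence so is $L\cY\to\tau_{\leq n}L\cY$. Thus $\pi_iL\cY$ is trivial for $i\leq n$.

For (2) and (4) we use the following observation. Let $\mathcal{Z}$ be pointed and connected, and suppose that $\tau_{\leq m}\mathcal{Z}$ is a log motivic space. Then $\tau_{\leq m}\mathcal{Z}\simeq\tau_{\leq m}L\mathcal{Z}$. Indeed, by (1) and Theorem \ref{thm:homotopy-sheaves}, both are initial among $m$-truncated log motivic spaces under $\mathcal{Z}$.

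(2) Since $L$ preserves finite products, $H=L\Omega\cY$ is a group object. Let $\mathcal{Z}$ be its classifying object in dividing sheaves. The map $\cY\to\mathcal{Z}$ is a colimit of the maps $(\Omega\cY)^r\to H^r$, so $L\cY\simeq L\mathcal{Z}$. By (1), $H$ is connected. Its homotopy sheaves are abelian, hence strictly $\bcube$-invariant by Theorems \ref{thm:homotopy-sheaves} and \ref{thm:dividing}. As in the proof of Theorem \ref{thm:homotopy-sheaves}, all truncations of $\mathcal{Z}$ are then log motivic spaces. The observation gives $\pi_iH=\pi_{i+1}\mathcal{Z}\cong\pi_{i+1}L\cY$.

(3) We may replace $\cY$ by $L\cY$, since this does not change the motive. By the classical Hurewicz theorem, $\widetilde\Z[\cY]$ is $n$-connective with $n$-th homology sheaf $\pi_n\cY$. By \cite[Theorem 5.7]{BM}, $\bcube$-localization of complexes preserves connectivity, and local complexes have strictly $\bcube$-invariant homology sheaves. So $\widetilde h_i(\cY)=0$ for $i<n$, and for every strictly $\bcube$-invariant $F$ we have
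\[
\Hom(\widetilde h_n(\cY),F)=\Hom(\widetilde\Z[\cY],F[n])=\Hom(\pi_n\cY,F).
\]
Both $\widetilde h_n(\cY)$ and $\pi_n\cY$ are strictly $\bcube$-invariant, so Yoneda's lemma applies.

(4) Again we may replace $\cY$ by $L\cY$. By the classical Freudenthal theorem, $\cY\to\Omega\Sigma\cY$ induces an equivalence on $\tau_{\leq2n-2}$. Hence $\tau_{\leq2n-2}\Omega\Sigma\cY$ is a log motivic space. For $i\leq2n-2$, the observation and (2) give
\[
\pi_i\cY\cong\pi_iL\Omega\Sigma\cY\cong\pi_{i+1}L\Sigma\cY.\qedhere
\]
\end{proof}

\end{document}
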